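\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Two-sided Online Bipartite Matching:\\ A 0.52-Competitive Integral Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online matching in bipartite graphs in which the vertices of both sides arrive in an adversarial order. Wang and Wong gave a $0.526$-competitive algorithm for the \emph{fractional} problem, and Tang recently showed that this ratio is optimal. For the \emph{integral} problem, the best known ratio was $1/2+\varepsilon$ for a small unspecified constant $\varepsilon>0$, due to Gamlath, Kapralov, Maggiori, Svensson and Wajc.

Our main result is a randomized integral algorithm with competitive ratio $0.52$. The optimal integral ratio therefore lies between $0.52$ and $0.5261\ldots$. The algorithm does not round a fractional matching. It is a variant of Ranking in which every vertex has an acceptance threshold and a random bid, and its primal-dual analysis allows arbitrary correlations among the decisions made on arrival. We do not reach the fractional optimum, and our proof does not cover non-bipartite graphs.
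\end{abstract}

\section{Introduction}

This paper concerns online matching with two-sided arrivals. The vertices of a bipartite graph $G=(L,R,E)$ appear one by one, each with its edges to earlier vertices. A new vertex can be matched at once to an unmatched earlier neighbor. Otherwise it waits, and may be chosen by a later neighbor. Decisions are final, and the goal is a large matching.

\paragraph{Fractional matching.}
The greedy algorithm is $1/2$-competitive. Wang and Wong~\cite{WW} broke this barrier for fractional matchings. Their water-filling algorithm, which also works in general graphs, has competitive ratio
\[
\Gamma^*=\max_{k\ge1}\left(1+\Big(\frac{k+1}{2}\Big)^{\frac{k+1}{2k}}\Big(\frac{k-1}{2}\Big)^{\frac{k-1}{2k}}\right)^{-1}=0.5261\ldots
\]
Tang~\cite{Tang} proved that no algorithm does better, even in bipartite graphs. Any strengthening of this guarantee must therefore come from the kind of matching that is produced.

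\paragraph{Integral matching.}
Wang and Wong asked whether greedy can be beaten by an integral algorithm, in bipartite or in general graphs. Gamlath et al.~\cite{GKMSW} answered both questions with a $(1/2+\Omega(1))$-competitive algorithm. Their gain over $1/2$ is a sufficiently small constant that is left unspecified. To our knowledge it has not been improved, even for bipartite graphs; see~\cite[Section~1]{Tang}.

\subsection{Our results and techniques}

\begin{theorem}\label{thm:main}
There is a randomized algorithm for integral online bipartite matching with two-sided arrivals such that, for every graph and every arrival order, its matching $M$ satisfies
$\E|M|\ge 0.52\cdot OPT$.
\end{theorem}

This closes more than three quarters of the gap between $1/2$ and $\Gamma^*$. The algorithm needs to know neither the bipartition nor the number of vertices. The theorem extends to integral $b$-matching with the LP of~\cite{WW}, in which edges may be used repeatedly: replace each vertex by as many consecutive copies as its capacity.

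\paragraph{Main ingredients.}
Every waiting vertex holds a random \emph{bid}. A new vertex takes the highest bid among its unmatched neighbors, provided that it exceeds a \emph{threshold}. In the analysis, a matched edge is worth $\beta=1/0.52$ units of vertex cover. The later endpoint receives the bid and the earlier endpoint keeps the rest.

The threshold of $v$ is deterministic. It is chosen so that $v$ is matched on arrival with probability at most $g(a_v)$, where $a_v$ is the expected amount that $v$ receives on arrival and $g$ is a concave function. This leaves $v$ enough probability of waiting to collect the missing $1-a_v$ later.

The obstacle is correlation. The event that a vertex $u$ waits may be strongly correlated with the competition that $u$ meets afterwards, and bounding correlations among unmatched vertices is the main work in~\cite{GKMSW}. We do not bound them. Instead, the bid distribution of $u$ depends on the probability that $u$ waits, and is designed to withstand the worst correlation with an event of that probability. Covering an edge then reduces to a monotonicity property and Jensen's inequality.

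\paragraph{Remark.}
The ideal statement is that integral algorithms achieve $\Gamma^*$ in all graphs. We neither prove nor refute it. Section~\ref{sec:hardness} identifies the step responsible for the remaining $0.006$ and the step that needs bipartiteness. As in~\cite{GKMSW}, the algorithm is defined through exact probabilities concerning its own execution. We make no claim about running time.

\subsection{Previous work}

\paragraph{General vertex arrivals.}
The closest results are \cite{WW,GKMSW,Tang}. Tang and Zhang~\cite{TZ} gave a second fractional algorithm with ratio $\Gamma^*$. Limiting the amount by which a vertex is matched through a function of its dual value is an idea of Wang and Wong, and our $g$ plays the role of their allocation function. Setting parameters from the distribution of the algorithm's own state is also done in~\cite{GKMSW}.

\paragraph{Ranking.}
Random priorities go back to Karp, Vazirani and Vazirani~\cite{KVV}. We use the randomized primal-dual method of Devanur, Jain and Kleinberg~\cite{DJK}, and our bids follow the price interpretation of Eden et al.~\cite{EFFS}. Huang et al.~\cite{HKTWZZ} analyzed Ranking in the fully online model, an easier model in which decisions can be postponed until a deadline. Lemma~\ref{lem:mono} is a version of the monotonicity property used in these works. Priorities that depend on the history of the graph appear in the Balanced Ranking algorithm~\cite{HTWZ}. The threshold rule, the bid distributions and the charging argument of Lemma~\ref{lem:charge} are the new elements here.

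\section{Preliminaries}

Let $V=L\cup R$, and let $OPT$ be the size of a maximum matching of $G$. A fractional vertex cover is a vector $y\in\mathbb R_{\ge0}^V$ with $y_u+y_v\ge1$ for all $(u,v)\in E$. By weak duality, every such vector satisfies $\sum_v y_v\ge OPT$. We write $z^+=\max\{z,0\}$.

\paragraph{Competitive analysis.}
The adversary is oblivious: it fixes the graph and the arrival order before the algorithm draws any random bits. An algorithm is $c$-competitive if $\E|M|\ge c\cdot OPT$ on every input.

\subsection{Allocation functions and bid distributions}

An \emph{allocation function} is a continuous, concave, nondecreasing function $g:[0,\infty)\to(0,1]$ with $g(1)=1$. Fix such a function and a number $\beta>1$.

\begin{definition}\label{def:support}
Let $\mu$ be a finite atomless measure on $(0,\beta)$, and put
\[
S(y)=\int \one[b\le y]\,(\beta-b)\,d\mu(b)\qquad(y\ge0).
\]
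We say that $\mu$ \emph{supports} $(p,r)\in[0,1]^2$ if its total mass is at most $p$, $S(\beta)=r$, and
\begin{equation}\label{eq:support}
S(y)\le y\cdot\min\{p,\ g(S(y))\}\qquad\text{for all }y\ge0 .
\end{equation}
The function $g$ is \emph{$\beta$-admissible} if, for every $z\in[0,1]$, some measure supports $(1-g(z),\,1-z)$.
\end{definition}

In our application $p$ is the probability that a vertex waits and $r$ is the amount that it still has to collect. The value $S(y)$ is the amount that it forgoes if only bids above $y$ are accepted. A measure that supports $(p,r)$ also supports $(p',r)$ for $p\le p'\le 1$. The zero measure supports every pair $(p,0)$.

\section{Online integral matching in bipartite graphs}

Throughout this section $g$ is $\beta$-admissible.

\subsection{The algorithm: $ThresholdRanking$}

When $v$ arrives, let $B_v$ be the highest bid of an unmatched earlier neighbor of $v$, or $0$ if there is none. The distribution of $B_v$, over all random choices made so far, is determined by the revealed graph and its arrival order. The algorithm therefore knows the functions
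\[
X_v(t)=\Pr[B_v>t],\qquad A_v(t)=\E\big[B_v\,\one[B_v>t]\big]\qquad(t\ge0).
\]

\begin{algorithm}[h!]
\caption{$ThresholdRanking$ with allocation function $g$}
\KwIn{An online bipartite graph $G$}
\KwOut{A matching $M$ of $G$}
\For{each arriving vertex $v$}{
$t_v\leftarrow\min\{t\ge0: X_v(t)\le g(A_v(t))\}$\;
$a_v\leftarrow A_v(t_v)$ and $p_v\leftarrow 1-X_v(t_v)$\;
\If{$B_v>t_v$}{match $v$ to the unmatched neighbor with the highest bid, breaking ties by arrival order\;}
Choose, by a fixed rule, a measure $\mu_v$ that supports $(p_v,(1-a_v)^+)$\;
Draw an independent bid $b_v$ with law $\mu_v/p_v$ on $(0,\beta)$, and $b_v=0$ with the remaining probability\;
}
\end{algorithm}

If $p_v=0$ we set $b_v=0$. The bid is drawn even if $v$ has been matched, in which case it is never used. A zero bid is never accepted. Note that $t_v,a_v,p_v,\mu_v$ do not depend on the realized bids, so the bids are mutually independent. Also, $p_v$ is the probability that $v$ \emph{waits}, that is, is not matched on arrival.

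\begin{lemma}\label{lem:threshold}
The algorithm is well defined, and every vertex $v$ satisfies
\begin{equation}\label{eq:threshold}
a_v=\E(B_v-t_v)^+ + t_v\,g(a_v).
\end{equation}
\end{lemma}
\begin{proof}
We use induction on the arrival order. Earlier bids have no positive atoms, so neither does $B_v$. Hence $X_v$ and $A_v$ are continuous on $[0,\infty)$. Since $X_v(\beta)=0<g(0)$, the minimum defining $t_v$ exists.

We have $p_v\ge1-g(a_v)$. If $a_v<1$, admissibility provides $\mu_v$. If $a_v\ge1$, the zero measure works.

By minimality and continuity, either $t_v=0$ or $X_v(t_v)=g(a_v)$. In both cases $t_vX_v(t_v)=t_vg(a_v)$. Substituting this into $a_v=\E(B_v-t_v)^++t_vX_v(t_v)$ gives~\eqref{eq:threshold}.
\end{proof}

\subsection{Analyzing $ThresholdRanking$}

Whenever an arriving vertex $v$ is matched to an earlier vertex $u$, set
\[
y_v=b_u,\qquad y_u=\beta-b_u.
\]
Unmatched vertices have value $0$. Thus $y\ge0$ and $\sum_v y_v=\beta|M|$. The expected value that $v$ receives on arrival is $a_v$. We show that $\E y$ is a fractional vertex cover.

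Fix an edge $(u,v)$ in which $u$ arrives first. Consider a \emph{modified run} in which $b_u$ is replaced by $0$, while all other bids and all thresholds are unchanged. Let $B_v^0$ be the value of $B_v$ in this run. It does not depend on $b_u$.

\begin{lemma}\label{lem:mono}
For every realization of the bids:
\begin{enumerate}
\item[(a)] $B_v\ge B_v^0$.
\item[(b)] If $u$ waits and $b_u>\max\{B_v^0,t_v\}$, then $u$ is matched to a later vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
Say $u\in L$. Call a vertex \emph{available} if it has arrived, is unmatched and has a positive bid. Let $L_1,R_1$ be the available vertices on the two sides in the real run, and let $L_0,R_0$ be those in the modified run. We claim that at all times
\[
L_1\supseteq L_0\qquad\text{and}\qquad R_1\subseteq R_0 .
\]
Up to and including the arrival of $u$, the runs make the same decisions. The claim holds during this period because $u$ is never available in the modified run.

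Suppose a later vertex $x$ arrives. On the side opposite to $x$, one run, which we call rich, has an available set $U$, and the other, poor, run has an available set $U'\subseteq U$. On the side of $x$ the inclusion goes the other way. If $x$ is matched in the poor run, it is also matched in the rich run. So $x$ becomes available in the rich run only if it does in the poor run, and the inclusion on the side of $x$ persists. If the rich run matches $x$ to $w$, then either $w\notin U'$ or the poor run also matches $x$ to $w$. So the inclusion on the opposite side persists too. This proves the claim, and (a) follows because $v\in R$.

For (b), we may assume that $u$ is still unmatched when $v$ arrives. No vertex has chosen $u$, so by induction the two runs have made the same decisions so far. The highest bid among the other unmatched neighbors of $v$ is therefore $B_v^0$, and $v$ chooses $u$.
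\end{proof}

The next lemma is the core of the analysis.

\begin{lemma}\label{lem:charge}
For every edge $(u,v)$ in which $u$ arrives first, $\E y_u\ge1-a_v$.
\end{lemma}
\begin{proof}
If $a_u\ge1$ there is nothing to prove. Otherwise $\mu_u\ne0$, so $p_u>0$. Write $p=p_u$ and $t=t_v$, and let $S$ be the function associated with $\mu_u$. Let $W$ be the event that $u$ waits, and let
\[
K=\max\{B_v^0,t\},\qquad D=\E[S(K)\mid W].
\]
We have $\Pr[W]=p$, and the pair $(\one_W,K)$ is independent of $b_u$. We assume nothing about the relation between $W$ and $K$.

By Lemma~\ref{lem:mono}(b), integrating first over $b_u$,
\[
\E y_u\ \ge\ a_u+\E\big[\one_W\,\one[b_u>K]\,(\beta-b_u)\big]
\ =\ a_u+\E\Big[\one_W\,\frac{1-a_u-S(K)}{p}\Big]\ =\ 1-D .
\]
It remains to prove $D\le a_v$.

Apply~\eqref{eq:support} at $y=K$ and split $K=(K-t)+t$. Using the first term of the minimum on $K-t\ge 0$ and the second on $t$, we get
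\begin{equation}\label{eq:split}
S(K)\le (K-t)\,p+t\,g(S(K)).
\end{equation}
Take expectations conditional on $W$. Since $g$ is concave,
\[
D\ \le\ \E[(K-t)\one_W]+t\,g(D)\ \le\ \E(B_v-t)^++t\,g(D).
\]
The second inequality holds because $K-t=(B_v^0-t)^+\le(B_v-t)^+$ by Lemma~\ref{lem:mono}(a). Put $h(s)=s-t\,g(s)$. Comparing with~\eqref{eq:threshold} gives
\[
h(D)\le \E(B_v-t)^+=h(a_v).
\]
If $t=0$, this says $D\le a_v$. If $t>0$, then $h$ is convex and $h(0)<0\le h(a_v)$. Hence $a_v>0$ and $h$ is strictly increasing on $[a_v,\infty)$. Again $D\le a_v$.
\end{proof}

\begin{theorem}\label{thm:general}
If $g$ is $\beta$-admissible, then $ThresholdRanking$ is $1/\beta$-competitive for integral online bipartite matching with two-sided arrivals.
\end{theorem}
\begin{proof}
Every vertex satisfies $\E y_v\ge a_v$. By Lemma~\ref{lem:charge}, $\E y_u+\E y_v\ge1$ on every edge. Weak duality gives $\beta\,\E|M|=\sum_v\E y_v\ge OPT$.
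\end{proof}

\subsection{Computing an allocation function}\label{sec:function}

We now need an admissible function with small $\beta$. For piecewise linear $g$, the next two lemmas reduce admissibility to one explicit inequality per breakpoint.

\begin{lemma}\label{lem:convex}
The set of supported pairs is convex.
\end{lemma}
\begin{proof}
Let $\mu_j$ support $(p_j,r_j)$, with associated function $S_j$, for $j=1,2$. For $\lambda\in[0,1]$, the measure $\lambda\mu_1+(1-\lambda)\mu_2$ has associated function $S=\lambda S_1+(1-\lambda)S_2$. The conditions on the total mass, on $S(\beta)$ and $S(y)\le yp$ are linear. The remaining condition follows from concavity:
\[
S(y)\le y\big(\lambda g(S_1(y))+(1-\lambda)g(S_2(y))\big)\le y\,g(S(y)).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:explicit}
Let $0\le\sigma\le r\le1$ and $p=g(\sigma)$, and suppose that $r<\beta p$. Then $(p,r)$ is supported if
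\begin{equation}\label{eq:mass}
\int_0^\sigma\frac{g(s)}{\beta g(s)-s}\,ds+p\ln\frac{\beta p-\sigma}{\beta p-r}\ \le\ p .
\end{equation}
\end{lemma}
\begin{proof}
Define $\pi(s)=s/\min\{p,g(s)\}$ on $[0,r]$. As $g$ is concave and $g(0)>0$, the function $s/g(s)$ is strictly increasing. So $\pi$ is continuous and strictly increasing, with $\pi(0)=0$ and $\pi(r)=r/p<\beta$.

Let $\mu$ be the image under $\pi$ of the measure $ds/(\beta-\pi(s))$ on $(0,r)$. It is atomless. Splitting the range of integration at $\sigma$ shows that its total mass is the left side of~\eqref{eq:mass}. Moreover,
\[
S(y)=\max\{s\in[0,r]:\pi(s)\le y\}.
\]
Hence $S(\beta)=r$ and $\pi(S(y))\le y$, which is~\eqref{eq:support}.
\end{proof}

\begin{lemma}\label{lem:table}
There is a $\frac{25}{13}$-admissible allocation function.
\end{lemma}
\begin{proof}
Let $\beta=25/13$. Let $g$ interpolate linearly between the points $(s_i,x_i)$ of Table~\ref{tab:g} and the point $(1,1)$, and let $g(s)=1$ for $s\ge1$. The reciprocals of the slopes on $[0,1]$ are, in order,
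\[
\tfrac{49}{52},\ 0.96,\ 0.98,\ 1,\ 1.02,\ 1.04,\ 1.06,\ 1.10,\ 1.15,\ \tfrac{62}{52},\ \tfrac{58}{48}.
\]
They increase, so $g$ is an allocation function.

Since $x_i+x_{10-i}=1$, the curve $z\mapsto(1-g(z),1-z)$, $z\in[0,1]$, is a polygonal path with vertices
\[
(x_i,\ 1-s_{10-i})\quad(0\le i\le10)\qquad\text{and}\qquad(0,0).
\]
The pair $(0,0)$ is supported. By Lemma~\ref{lem:convex} it suffices to treat the other eleven vertices. We apply Lemma~\ref{lem:explicit} with $p=x_i$, $\sigma=s_i$ and $r=1-s_{10-i}$. Put
\[
n_i=13(\beta p-\sigma)=25x_i-13s_i,\qquad m_i=13(\beta p-r)=25x_i-13(1-s_{10-i}).
\]
The table shows that $n_i>m_i>0$, so $\sigma<r<\beta p$.

On $[s_{i-1},s_i]$ the integrand in~\eqref{eq:mass} is a ratio of affine functions. Its integral over this interval is
\[
J_i=\frac{13(s_i-s_{i-1})}{n_i-n_{i-1}}
\left(x_i-x_{i-1}-\frac{x_in_{i-1}-x_{i-1}n_i}{n_i-n_{i-1}}\,\ln\frac{n_i}{n_{i-1}}\right).
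\]
Condition~\eqref{eq:mass} thus reads
\[
T_i:=J_1+\dots+J_i+x_i\ln\frac{n_i}{m_i}\ \le\ x_i .
\]
The last column of the table verifies it for every $i$.
\end{proof}

\begin{table}[h!]
\centering
\begin{tabular}{|r|cc|rr|ccc|}
\hline
$i$ & $s_i$ & $x_i$ & $n_i$ & $m_i$ & $J_i\le$ & $x_i\ln(n_i/m_i)\le$ & $T_i\le$\\
\hline
0 & 0.000 & 0.048 & 1.200 & 0.446 & -- & 0.04751 & 0.04751\\
1 & 0.049 & 0.100 & 1.863 & 0.940 & 0.03048 & 0.06841 & 0.09889\\
2 & 0.145 & 0.200 & 3.115 & 1.945 & 0.07468 & 0.09420 & 0.19936\\
3 & 0.243 & 0.300 & 4.341 & 3.015 & 0.08527 & 0.10936 & 0.29979\\
4 & 0.343 & 0.400 & 5.541 & 4.137 & 0.09201 & 0.11689 & 0.39933\\
5 & 0.445 & 0.500 & 6.715 & 5.285 & 0.09733 & 0.11974 & 0.49951\\
6 & 0.549 & 0.600 & 7.863 & 6.459 & 0.10199 & 0.11802 & 0.59978\\
7 & 0.655 & 0.700 & 8.985 & 7.659 & 0.10631 & 0.11178 & 0.69985\\
8 & 0.765 & 0.800 & 10.055 & 8.885 & 0.11264 & 0.09897 & 0.79968\\
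9 & 0.880 & 0.900 & 11.060 & 10.137 & 0.12035 & 0.07843 & 0.89949\\
10 & 0.942 & 0.952 & 11.554 & 10.800 & 0.06601 & 0.06425 & 0.95132\\
\hline
\end{tabular}
\caption{The allocation function. The entries $s_i,x_i,n_i,m_i$ are exact. The last three columns are upper bounds.}
\label{tab:g}
\end{table}

Since $13/25=0.52$, Theorem~\ref{thm:main} follows from Theorem~\ref{thm:general} and Lemma~\ref{lem:table}.

The table is needed only for the value of the constant. For example, take $\beta=1.965$ and $g(s)=0.04+0.96s$ on $[0,1]$. The only pair to check is $(0.96,1)$, for which the left side of~\eqref{eq:mass} is below $0.957$. A linear function thus already gives a ratio above $0.508$.

\section{Hardness and the remaining gap}\label{sec:hardness}

Tang~\cite[Theorem~1.1]{Tang} proved that, for every constant $\Gamma>\Gamma^*$, no algorithm is $\Gamma$-competitive for fractional online bipartite matching with two-sided arrivals. The edge probabilities of a randomized integral algorithm form an online fractional matching, so this bound applies to integral algorithms as well. With Theorem~\ref{thm:main}, the optimal integral ratio lies in $[0.52,\Gamma^*]$.

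\paragraph{Where the ratio is lost.}
The difference from the fractional bound comes from the term $p$ in~\eqref{eq:support}. Without that term, the construction of Lemma~\ref{lem:explicit} would only require
\[
\int_0^{1-z}\frac{g(s)}{\beta g(s)-s}\,ds\le1-g(z)\qquad\text{for all }z\in[0,1].
\]
Substituting $g(z)=(z+f(1-z))/\beta$ turns this into
\[
1+f(1-z)+\int_z^1\frac{1-\theta}{f(\theta)}\,d\theta\le\beta\qquad\text{for all }z\in[0,1].
\]
This is the program solved by Wang and Wong, whose optimum is $\beta=1/\Gamma^*$. We use the term $p$ only in~\eqref{eq:split}, where it offsets the conditioning on $W$. If $W$ and $K$ were independent, the bound $g\le1$ would be enough there. They are not independent in general.

\paragraph{Where bipartiteness is used.}
Only Lemma~\ref{lem:mono}(a) needs it, and that statement fails on a triangle arriving in the order $u,x,v$. If $x$ accepts the bid of $u$, then $B_v=0$. In the modified run $x$ waits, so $B_v^0=b_x$, which may be positive.

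\section{Discussion and open problems}

We have shown that in bipartite graphs with two-sided arrivals, integrality costs at most about $0.006$ in the competitive ratio. Whether it costs anything remains open. Rough numerical optimization, which is not part of any proof above, suggests that other choices of $g$ gain very little. Reaching $\Gamma^*$ by this approach seems to require a proof that many neighbors of a vertex cannot have nearly identical waiting events.

For general graphs, the best known integral ratio is still the $1/2+\Omega(1)$ of~\cite{GKMSW}. It would be interesting to know whether the compensation arguments developed for Ranking in non-bipartite graphs~\cite{HKTWZZ} can replace Lemma~\ref{lem:mono}(a).

\begin{thebibliography}{99}

\bibitem{DJK}
N.~R. Devanur, K.~Jain, and R.~D. Kleinberg.
Randomized primal-dual analysis of RANKING for online bipartite matching.
In \emph{SODA}, 2013.

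\bibitem{EFFS}
A.~Eden, M.~Feldman, A.~Fiat, and K.~Segal.
An economic-based analysis of RANKING for online bipartite matching.
arXiv:1804.06637, 2018.

\bibitem{GKMSW}
B.~Gamlath, M.~Kapralov, A.~Maggiori, O.~Svensson, and D.~Wajc.
Online matching with general arrivals.
In \emph{FOCS}, pages 26--37, 2019. arXiv:1904.08255.

\bibitem{HKTWZZ}
Z.~Huang, N.~Kang, Z.~G. Tang, X.~Wu, Y.~Zhang, and X.~Zhu.
Fully online matching.
\emph{Journal of the ACM}, 67(3), 2020.

\bibitem{HTWZ}
Z.~Huang, Z.~G. Tang, X.~Wu, and Y.~Zhang.
Fully online matching II: Beating Ranking and Water-filling.
In \emph{FOCS}, 2020.

\bibitem{KVV}
R.~M. Karp, U.~V. Vazirani, and V.~V. Vazirani.
An optimal algorithm for on-line bipartite matching.
In \emph{STOC}, pages 352--358, 1990.

\bibitem{Tang}
Z.~G. Tang.
Optimal competitive ratio of two-sided online bipartite matching.
arXiv:2602.18049, 2026.

\bibitem{TZ}
Z.~G. Tang and Y.~Zhang.
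Improved bounds for fractional online matching problems.
In \emph{EC}, pages 279--307, 2024.

\bibitem{WW}
Y.~Wang and S.~C.-W. Wong.
Online vertex cover and matching: Beating the greedy algorithm.
arXiv:1305.1694, 2013. Conference version: Two-sided online bipartite matching and vertex cover: Beating the greedy algorithm, in \emph{ICALP}, pages 1070--1081, 2015.

\end{thebibliography}

\end{document}
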